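\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}

\title[The speed of invasion under long dispersal]{A criterion for finite speed of invasion under long dispersal and local competition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The spread of populations with local competition and offspring dispersal of unbounded range is studied in dimension $d\ge1$. The models are the Bolker-Pacala model in $\R^d$ and the simple epidemic (long-range first-passage percolation) in $\Z^d$. It is proved that the speed is finite if and only if $\int_1^\infty r\,\bar b(r)^{2/(d+1)}dr<\infty$, where $\bar b(r)$ is the probability of dispersing to distance at least $r$. In the Bolker-Pacala model, necessity is obtained for supercritical reproduction and weak competition. For $d=1$, this is Mollison's finite variance criterion. For $d\ge2$, it is strictly stronger than the finiteness of the moment of order $d+1$, and for kernels decaying as $|x|^{-2d-1}$ the invaded region has radius of order $t(\log t)^{(d+1)/2}$.
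\end{abstract}

\maketitle

\section{Introduction}

\subsection{Posing}

The pace at which a population takes over an empty habitat is set by the few individuals that settle far from their parents. Let $b$ be the law of the displacement of an offspring, and put $\bar b(r)=b(\{|\xi|\ge r\})$. If the population is described by a continuous density, a finite speed requires $\bar b$ to decay exponentially, see \cite{Ga,Mo2}. Discrete populations of limited density behave differently. In 1972, Mollison \cite{Mo1} proved that the stochastic simple epidemic on the line has finite velocity exactly when $b$ has finite variance.

To our knowledge, no such criterion has been found for $d\ge2$. The closest result is due to Chatterjee and Dey \cite{CD}. For the simple epidemic in $\Z^d$ with a kernel decaying as $|x|^{-\alpha}$, they proved that the growth is linear if $\alpha>2d+1$ and superlinear if $\alpha<2d+1$. This leaves out the exponent $2d+1$, at which any criterion has to be decided. For that exponent, the heuristic analysis of Hallatschek and Fisher \cite{HF} suggests the growth law $t\log t$.

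In the epidemic, each site holds at most one individual. In the Bolker-Pacala model of spatial ecology \cite{BP,Eth,FM}, the density is limited only through deaths caused by competition, and these deaths also destroy monotonicity. For a lattice version of this model with jumps of finite range, Maillard and Penington \cite{MP} found the speed in the limit of weak competition. A pure birth process on the line with a capped birth rate and a power-law kernel was studied in \cite{Bez}.

In this article, we obtain the criterion for both models in all dimensions. We start from the idea behind the work of Kozitsky and Tana\'s \cite{KT}, see also \cite{KK}: competition at short distances, however weak, dominates the effect of dispersal of any range. There it takes the form of a superstability inequality, cf. \cite{Ru}, and yields a global evolution of sub-Poissonian states. The speed of spread is not considered there. We apply a weighted version of this idea to every family of descendants, at every length scale.

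\subsection{The overview}

Set
\begin{equation}\label{JV}
q=\frac{2}{d+1},\qquad J(b)=\int_1^\infty r\,\bar b(r)^q\,dr,\qquad
V(t)=\Big(1+\int_1^t r\,\bar b(r)^q\,dr\Big)^{1/q}.
\end{equation}
Our results, stated precisely in Sect.~\ref{S3}, are the following.
\begin{itemize}
\item[1.] The speed is finite if $J(b)<\infty$ and infinite otherwise (Theorem \ref{T1}).
\item[2.] If $d\ge2$ and $\bar b(r)=O(r^{-d-1})$, the radius of the invaded region lies between constant multiples of $tV(\sqrt t)$ and $tV(t)$ (Theorem \ref{T2}). For $\alpha=2d+1$, both are of order $t(\log t)^{(d+1)/2}$, which exceeds $t\log t$.
\end{itemize}

The exponent $q$ has an informal explanation. Suppose that displacements shorter than $r$ produce speed $v$. A displacement of length $r$ then saves time of order $r/v$. Without losing this gain, a line of descent of length $\Delta$ can wait for a time of order $r/v$ and deviate sideways by about $\sqrt{r\Delta}$. It thus finds a suitable displacement when $\Delta(r\Delta)^{(d-1)/2}(r/v)\bar b(r)\approx1$. The relative increase of the speed is then $r/\Delta\approx r^2\bar b(r)^qv^{-q}$, so that each dyadic scale adds $r^2\bar b(r)^q$ to $v^q$.

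In Sect.~\ref{S4}, we prove the upper bound by a recursion for Laplace transforms, which is closed by the density bound for families. In Sect.~\ref{S5}, we show that colonies persist and can be steered in spite of the deaths. In Sect.~\ref{S6}, this is used to collect the gain at each scale.

Several tools come from earlier work. Summing the quadratic costs of detours over scales goes back to Jones \cite{Jo}, and was used for heavy-tailed last passage percolation by Ganguly, Ginsburg and Nam \cite{GGN}. Cutting paths at long steps is familiar from \cite{Bis,CD}. The contour and restart arguments are those of oriented percolation \cite{Du}. Contours were combined with density bounds uniform in the initial state in \cite{MP}. All the estimates that we use are proved below.

\section{Preliminaries and the Models}

\subsection{Notation}

The states of our systems are finite sets $\gamma\subset\R^d$, whose points are called particles. We write $\langle\gamma,f\rangle=\sum_{x\in\gamma}f(x)$ and $\langle f\rangle=\int f\,dx$. By $B(x,r)$ we denote a closed ball, and $u$ is always a unit vector. The law of the process $\gamma_t$ started from $\gamma$ is $\PP_\gamma$. The letters $c,C$ stand for positive constants that may change from line to line. Put
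\[
S_0=\{|\xi|<1\},\qquad S_j=\{2^{j-1}\le|\xi|<2^j\},\quad j\ge1.
\]

\subsection{The models}

The Bolker-Pacala model (BP) has the generator
\begin{align}
(LF)(\gamma)&=\sum_{x\in\gamma}\Big(m+\frac1N E^a(x,\gamma\setminus x)\Big)[F(\gamma\setminus x)-F(\gamma)]\label{L}\\
&\quad+\sum_{x\in\gamma}\int b(\xi)[F(\gamma\cup\{x+\xi\})-F(\gamma)]\,d\xi,\nonumber
\end{align}
where $E^a(x,\eta)=\sum_{y\in\eta}a(x-y)$. Here $m\ge0$ is the mortality, and $N\ge1$ sets the carrying capacity.

\begin{assumption}\label{A1}
In BP, the kernels satisfy:
\begin{itemize}
\item[(i)] $b$ is a rotation invariant probability density;
\item[(ii)] $a\ge0$ is measurable and even, and the numbers $a_z=\sup\{a(x):|x-z|_\infty\le1/2\}$, $z\in\Z^d$, have a finite sum;
\item[(iii)] $a\ge a_*$ on $B(0,r_*)$ for some $a_*>0$ and $r_*\in(0,1]$.
\end{itemize}
\end{assumption}

In the simple epidemic (SE), the states are subsets of $\Z^d$ and there are no deaths. At rate one, each $x\in\gamma$ draws $\xi$ from $b$, and $\gamma$ is replaced by $\gamma\cup\{x+\xi\}$. We call this event a birth even if the site $x+\xi$ is occupied, in which case no particle is created. Equivalently, $\gamma_t$ is the ball of first-passage percolation with independent exponential edge weights of rates $b(x-y)$.

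\begin{assumption}\label{A2}
In SE, $b$ is an even probability distribution on $\Z^d$, positive at the unit coordinate vectors. There is $c_0>0$ such that, for all large $j$ and all $u$,
\begin{equation}\label{iso}
b(\{\xi\in S_j:\ \xi\cdot u\ge|\xi|/2\})\ge c_0\,b(S_j).
\end{equation}
\end{assumption}

Condition \eqref{iso} holds if $b(\xi)$ is comparable to a regularly varying function of $|\xi|$. It is automatic in BP. In both models, $|\gamma_t|$ is dominated by a Yule process, so there is no explosion and all moments are finite.

A birth has \emph{class} $j$ if its displacement lies in $S_j$. The \emph{$k$-family} of a particle consists of this particle and its descendants through births of classes at most $k$.

The following is the version of the inequality of \cite{KK,KT} that we need. Its proof is given in the Appendix.

\begin{proposition}\label{Pkey}
Under Assumption \ref{A1}, the following holds.
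\begin{itemize}
\item[(a)] There is $\omega>0$ such that, for each integrable $f>0$ satisfying
\begin{equation}\label{slow}
f(x)\le e^{|x-y|}f(y),\qquad x,y\in\R^d,
\end{equation}
and each finite $\eta$,
\begin{equation}\label{key}
a_*\langle\eta,f\rangle+\sum_{x\in\eta}f(x)E^a(x,\eta\setminus x)\ge\omega\,\frac{\langle\eta,f\rangle^2}{\langle f\rangle}.
\end{equation}
\item[(b)] There is an integrable $\theta>0$ satisfying \eqref{slow} such that $b*\theta\le2\theta$, the ratio $a/\theta$ is bounded and vanishes at infinity, and the translates $\theta_z=\theta(\cdot-z)$ obey $\sum_{z\in\Z^d}\theta_z\le1/4$.
\end{itemize}
\end{proposition}

\section{The Speed of Invasion: Posing}\label{S3}

\subsection{The statements}

Let $R_t=\max\{|x|:x\in\gamma_s,\ s\le t\}$, and let
\[
\underline R_t=\min_{|u|=1}\max\{x\cdot u:\ x\in\gamma_s,\ s\le t\}\le R_t
\]
be the distance covered in the slowest direction. The initial state is always finite and nonempty. We call the model \emph{viable} if it is SE, or if it is BP with $m<1$ and $N\ge N_0$, where $N_0=N_0(a,b,m)$ is fixed in Sect.~\ref{S5}.

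\begin{theorem}\label{T1}
For both models, in every dimension $d\ge1$, the following holds.
\begin{itemize}
\item[(i)] If $J(b)<\infty$, there is a constant $C$ such that $\limsup_{t\to\infty}R_t/t\le C$ almost surely.
\item[(ii)] If $J(b)=\infty$ and the model is viable, then $\underline R_t/t\to\infty$ with positive probability. In SE, this probability is one.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Let $d\ge2$ and $\bar b(r)=O(r^{-d-1})$. For both models, there are $c,C>0$ such that:
\begin{itemize}
\item[(i)] $\limsup_{t\to\infty}R_t/(tV(t))\le C$ almost surely;
\item[(ii)] if the model is viable, $\liminf_{t\to\infty}\underline R_t/(tV(\sqrt t))\ge c$ with positive probability, which in SE equals one.
\end{itemize}
\end{theorem}

Evaluating the integrals in \eqref{JV} gives the following.

\begin{corollary}\label{Cor}
Let $d\ge2$, let the model be viable, and let $\bar b(r)\asymp r^{-d-1}(\log r)^{-\sigma}$ with $\sigma\ge0$. Then, with positive probability (almost surely in SE), both $R_t$ and $\underline R_t$ are of order
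\[
\begin{cases}
t(\log t)^{(d+1)/2-\sigma},&\sigma<(d+1)/2,\\
t(\log\log t)^{(d+1)/2},&\sigma=(d+1)/2,\\
t,&\sigma>(d+1)/2.
\end{cases}
\]
\end{corollary}

\begin{remark}
For $d=1$, the condition $J(b)<\infty$ means finite variance. The obvious extension, a finite moment of order $d+1$, is not sufficient for $d\ge2$: take $1<\sigma\le(d+1)/2$ in Corollary \ref{Cor}. The upper bounds hold for all $m$ and $N$. We make no claim about lower bounds under strong competition, nor about the convergence of $R_t/t$.
\end{remark}

The proofs use two consequences of Proposition \ref{Pkey}.

\subsection{The density bounds}

\begin{lemma}\label{Lmean}
Let $\eta_t$ be either $\gamma_t$ or the living part of the $k$-family of a particle of $\gamma_0$. Then
\[
\E|\eta_t\cap B(x,r)|\le Cr^d,\qquad x\in\R^d,\ r\ge1,\ t\ge0,
\]
where $C$ depends only on the model and on $|\eta_0|$.
\end{lemma}

\begin{proof}
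In SE, this is obvious. In BP, put $y(t)=\E\langle\eta_t,\theta_z\rangle$. We keep only the deaths caused by members of $\eta_t$, and obtain from Proposition \ref{Pkey} and Jensen's inequality that
\[
\dot y\le(2+a_*)y-\frac{\omega}{N\langle\theta\rangle}\,y^2 .
\]
Hence $y(t)\le\max\{|\eta_0|,CN\}$. Now sum over the points $z\in\Z^d\cap B(x,r+\sqrt d)$.
\end{proof}

\begin{lemma}\label{Lexp}
In BP, put $Y^z_t=\langle\gamma_t,\theta_z\rangle$. There is $C_0\ge1$, independent of $N$, such that for each $\gamma$ and each finite $S\subset\Z^d$:
\begin{itemize}
\item[(a)] $\PP_\gamma(Y_t^z>C_0N\text{ for all }z\in S)\le e^{-N|S|}$ for each $t\ge1$;
\item[(b)] if $Y^z_0\le2C_0N$ on $S$, then $\PP_\gamma(\sup_{t\le1}Y^z_t>3C_0N\text{ for all }z\in S)\le e^{-N|S|}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f=\sum_{z\in S}\theta_z$, $Y=\langle\gamma,f\rangle$ and $s\in[0,2]$. Then $g=s^2f\le1$, so that $e^g-1\le2g$ and $1-e^{-g}\ge g/2$. By Proposition \ref{Pkey},
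\[
e^{-s^2Y}(\partial_s+L)e^{s^2Y}\le(10+a_*)\,sY-\frac{\omega\,(sY)^2}{2N\langle\theta\rangle|S|}\le(C_0-1)N|S|
\]
for a suitable $C_0$. The same estimate applies to every subset of $S$. Therefore, for $t_0\in\{0,1\}$ and arbitrary stopping times $\tau_z$,
\[
\exp\Big(\sum_{z\in S}(t_0+t\wedge\tau_z)^2\,Y^z_{t\wedge\tau_z}-(C_0-1)N|S|t\Big),\qquad 0\le t\le1,
\]
is a supermartingale. The choice $t_0=0$, $\tau_z=\infty$ gives (a) for $t=1$, and the Markov property gives it for $t>1$. For (b), take $t_0=1$ and let $\tau_z$ be the first time when $Y^z_t>3C_0N$.
\end{proof}

\section{The Upper Bound}\label{S4}

In this section, we assume that $\bar b(r)=O(r^{-d-1})$. Since $\bar b$ is monotone, this holds whenever $J(b)<\infty$.

\subsection{The statement}

Put
\[
\beta_0=2,\qquad \beta_k=\bar b(2^{k-1})+2^{-k(d+2)}\quad(k\ge1),\qquad \alpha_k=2^{k(d+1)}\beta_k.
\]
The sequence $\beta_k$ is decreasing and bounds the rate at which a particle gives births of class at least $k$. The sequence $\alpha_k$ is bounded, and
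\begin{equation}\label{sumV}
\sum_{j\le k}\alpha_j^q\le CV(2^k)^q.
\end{equation}
Let $\eta^k_t$ be the living part of the $k$-family of a particle located at the origin at time zero. Define
\[
Z_k(\lambda,v)=\sup_{\gamma\ni0}\ \sup_{|u|=1}\ \E_\gamma\int_0^\infty\sum_{x\in\eta^k_t}e^{\lambda(x\cdot u-vt)}\,dt .
\]
The supremum over $\gamma$ lets us use the strong Markov property in place of monotonicity.

\begin{lemma}\label{Lup}
There are $A,v_0\ge1$ such that the sequences defined by
\begin{equation}\label{vk}
\delta_k=(A\alpha_k/v_k)^q,\qquad v_{k+1}=v_k(1+\delta_k),
\end{equation}
satisfy $\delta_k\le1/2$ and $\beta_kZ_k(2^{-k},v_k)\le1$ for all $k\ge0$.
\end{lemma}

\subsection{Saturation: proof of Lemma \ref{Lup}}

Competition enters through the exponent $3/4<1$ in the next statement.

\begin{lemma}\label{Lsat}
There is $C_*$ such that, for all $k$, $\lambda\in(0,1]$, $\delta\in(0,1/2]$, $v>0$ and $A\ge1$, with $W=\lambda^{-d-1}v^{-1}\delta^{-1/q}$,
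\[
Z_k(\lambda,v)\le AW\quad\Longrightarrow\quad Z_k(\lambda/2,(1+\delta)v)\le C_*A^{3/4}W.
\]
\end{lemma}

\begin{proof}
Fix $\gamma\ni0$ and define a measure $\nu$ on $\R^d\times[0,\infty)$ by
\[
\int f\,d\nu=\lambda^{d+1}v\,\E_\gamma\int_0^\infty\sum_{x\in\eta^k_t}f(\lambda x,\lambda vt)\,dt .
\]
By Lemma \ref{Lmean} and the hypothesis, for all unit balls $U$, intervals $I$ and directions $u$,
\begin{equation}\label{nu}
\nu(U\times I)\le C|I|,\qquad \int e^{x\cdot u-s}\,\nu(dx,ds)\le H:=A\delta^{-1/q}.
\end{equation}
Fix a direction $u_0$, and put $\vartheta=(1+\delta)/2\in[1/2,3/4]$ and $h=|x|-s$. We have to show that the $\nu$-integral of
\begin{equation}\label{split}
e^{x\cdot u_0/2-\vartheta s}=e^{\vartheta h}\,e^{-\delta|x|/2}\,e^{-(|x|-x\cdot u_0)/2}
\end{equation}
is at most $CA^{3/4}\delta^{-1/q}$.

Let $\Sigma_j$ be a maximal $2^{-j/2}$-separated set of directions. Then $S_j$ is covered by the sectors
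\[
S_{j,u}=\{x\in S_j:\ |x-|x|u|\le2^{-j/2}|x|\},\qquad u\in\Sigma_j.
\]
On $S_{j,u}$ we have $|x|-x\cdot u\le1/2$, and this sector is covered by $C2^{j(d+1)/2}=C2^{j/q}$ unit balls. Hence, by the two bounds in \eqref{nu},
\[
\nu(x\in S_{j,u},\ i\le h<i+1)\le C\min\{2^{j/q},He^{-i}\},\qquad i\in\Z.
\]
Summing two geometric series, we get
\[
\int_{x\in S_{j,u}}e^{\vartheta h}\,d\nu\le CH^\vartheta2^{j(1-\vartheta)/q}.
\]
For $n\ge1$, at most $Cn^{d-1}$ elements of $\Sigma_j$ satisfy $|u-u_0|\le n2^{-j/2}$. For each of the other elements, $|x|-x\cdot u_0\ge cn^2-C$ on $S_{j,u}$. Thus the suprema over $S_{j,u}$ of the last factor in \eqref{split} have a sum over $u\in\Sigma_j$ that is bounded uniformly in $j$. The integral of \eqref{split} is therefore at most
\[
CH^\vartheta\sum_{j\ge0}2^{j(1-\vartheta)/q}e^{-\delta2^j/4}\le CH^\vartheta\delta^{-(1-\vartheta)/q}=CA^\vartheta\delta^{-1/q}.
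\]
All the constants are uniform in $\vartheta\in[1/2,3/4]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lup}]
Choose $A\ge1$ with $C_*A^{-1/4}\le1/4$. Then choose $v_0\ge5$ so large that $(A\sup_k\alpha_k/v_0)^q\le1/2$, which gives $\delta_k\le1/2$. Ignoring the deaths, we have $\E\sum_{x\in\eta^0_t}e^{x\cdot u}\le e^{et}$. Hence $Z_0(1,v_0)\le1/(v_0-e)\le1/2$, which is the claim for $k=0$.

Assume the claim for $k$. For $\lambda=2^{-k}$, $v=v_k$ and $\delta=\delta_k$, we have $AW=1/\beta_k$ by \eqref{vk}. By Lemma \ref{Lsat}, the number $Z=Z_k(2^{-k-1},v_{k+1})$ then satisfies $\beta_kZ\le1/4$.

A $(k+1)$-family is a union of $k$-families. Apart from the first, they are founded at births of class $k+1$, and we arrange them in generations according to the number of such births in their ancestry. Give a founder born at $(x,t)$ the weight $\exp(2^{-k-1}(x\cdot u-v_{k+1}t))$. By the strong Markov property, the $k$-family of a founder of weight $w$ contributes at most $wZ$ to the expectation defining $Z_{k+1}$. Moreover, it produces founders of expected total weight at most $e\beta_{k+1}Zw\le ew/4$. Summing over the generations, we obtain
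\[
\beta_{k+1}Z_{k+1}(2^{-k-1},v_{k+1})\le\frac{1/4}{1-e/4}<1.\qedhere
\]
\end{proof}

\subsection{Proof of claims (i) of Theorems \ref{T1} and \ref{T2}}

Take $n$ with $2^n\ge R_0$, and put $t_n=2^n/v_n$ and $r=13\sqrt d\,2^n$. Let $\zeta$ be the minimum of $t_n$ and the first time a particle is born outside $B(0,r)$. By Lemma \ref{Lmean}, the expected number of births of class at least $j$ up to time $\zeta$ does not exceed
\begin{equation}\label{births}
C\beta_jt_n2^{nd}.
\end{equation}

A \emph{$j$-stretch} is a pair of births, both of class at least $j$, such that the parent in the second belongs to the $j$-family of the child in the first. Let these births occur at times $t<t'$, let the child in the first be at $x$, and let the parent in the second be at $x'$. We call the stretch \emph{fast} if $t\le\zeta$ and
\[
(x'-x)\cdot u-v_n(t'-t)\ge2^{(j+n)/2}
\]
for one of the $2d$ coordinate directions $u$. For $j\le n$, we have $v_j\le v_n$. By Lemma \ref{Lup}, the conditional expected number of fast $j$-stretches beginning with a given birth is thus at most
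\[
2d\,\beta_jZ_j(2^{-j},v_j)\exp(-2^{(n-j)/2})\le2d\exp(-2^{(n-j)/2}).
\]
Let $E_n$ be the event that a fast $j$-stretch exists for some $j\le n$, or that a birth of class larger than $n$ occurs by time $\zeta$. By \eqref{births},
\begin{equation}\label{En}
\PP(E_n)\le Ct_n2^{nd}\sum_{j\le n}\beta_j\exp(-2^{(n-j)/2})\le C\sum_{j\le n}2^{j-n}\frac{\alpha_j}{v_j}.
\end{equation}

Suppose that $E_n$ does not occur, and consider the line of births leading to a particle $x$ born by time $\zeta$. Mark a birth if its class exceeds all the earlier classes in this line, or all the later ones. The first and the last births are marked, and each class has at most two marked births. Two consecutive marked births form a $j$-stretch, where $j$ is the smaller of their classes. Each $j$ arises in this way at most twice. Hence, for each coordinate direction $u$,
\[
x\cdot u\le R_0+v_nt_n+2\sum_{j\le n}\big(2^j+2^{(j+n)/2}\big)<13\cdot2^n .
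\]
So $|x|<r$, and consequently $R_{t_n}\le r$.

By \eqref{vk} and $\delta_j\le1/2$, we have $v_{j+1}^q-v_j^q\asymp\alpha_j^q$. Also $\alpha_j\le C\alpha_j^q$. If $J(b)<\infty$, then $\sum_j\alpha_j<\infty$ by \eqref{sumV}. If $d\ge2$, then $q<1$ and
\[
\sum_j\frac{\alpha_j}{v_j}\le C\sum_j\frac{v_{j+1}^q-v_j^q}{v_{j+1}}\le C\int_1^\infty s^{-1/q}\,ds<\infty.
\]
In either case, \eqref{En} is summable in $n$. Since $4/3\le t_n/t_{n-1}\le2$, the Borel-Cantelli lemma shows that, almost surely for all large $n$,
\[
R_t\le26\sqrt d\,v_nt,\qquad t_{n-1}\le t\le t_n.
\]
For such $t$, we have $2^n\le2v_nt$. By \eqref{sumV} and the bound on $\bar b$, it follows that $v_n^q\le CV(2^n)^q\le CV(t)^q+C\log(2v_n)$. Hence $v_n\le CV(t)$, which proves both claims. \qed

\section{The Colonization Lemma}\label{S5}

\subsection{The statement}

The lower bound uses the dynamics through the following lemma. In it, $\G(x,\rho)$ is the set of states with a colony near $x$, the parameter $\rho$ measuring its reliability, and $\Q(x)$ is the set of states in which a newcomer can settle near $x$. The numbers $\rho,\rho',\rho_*$ are always nonnegative integer powers of two.

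\begin{lemma}[Colonization]\label{Lcol}
For a viable model, there are measurable sets of states $\G(x,\rho)$ and $\Q(x)$, $x\in\R^d$, and constants $c_1>0$ and $C_1,l,\rho_*\ge1$ with the following properties. Let $\tau(x,\rho)$ be the hitting time of $\G(x,\rho)$, and let $\rho,\rho'\ge\rho_*$.
\begin{itemize}
\item[(a)] Each $\gamma\in\G(x,\rho)$ meets $B(x,C_1\rho)$ and, for all $y$, satisfies
\[
\PP_\gamma(\tau(y,\rho')>t)\le t^22^{-\min\{\rho,\rho'\}},\qquad\text{where } t=C_1(|x-y|+\rho+\rho').
\]
\item[(b)] If $\gamma\in\G(x,\rho)$, $w\in\R^d$ and $C_1\rho\le t\le2^\rho$, then
\[
\PP_\gamma\big(\gamma_t\cap B(x,l)\neq\varnothing,\ \gamma_t\in\Q(w)\big)\ge c_1.
\]
\item[(c)] If $\gamma\in\Q(w)$ and $|w'-w|\le l$, with $w'\in\Z^d$ in SE, then
\[
\PP_{\gamma\cup\{w'\}}(\tau(w,\rho)\le C_1\rho)\ge c_1 .
\]
\item[(d)] Each nonempty $\gamma$ contains $w$ such that, with positive $\PP_\gamma$-probability (one in SE), $\tau(w,\rho)\le2C_1\rho$ for all large $\rho$.
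\end{itemize}
\end{lemma}

In SE, let $\G(x,\rho)$ consist of the states containing the lattice point $\lfloor x\rfloor$, let $\Q(x)$ consist of all states, and take $l=\sqrt d$. Along a shortest lattice path, $\tau(y,\rho')$ is dominated by a sum of at most $\sqrt d|x-y|+d$ independent exponential variables of a fixed rate. This gives (a), (c) and, by the Borel-Cantelli lemma, (d). Claim (b) is trivial.

The rest of the section deals with BP, with $m<1$. None of the constants below depends on $N$, and $N_0$ is chosen last.

\subsection{Nests}

Put $\kappa=(1-m)/10$. Call a point $x$ \emph{calm} in $\gamma$ if $\langle\gamma,\theta_z\rangle\le3C_0N$ for a lattice point $z$ nearest to $x$. By Proposition \ref{Pkey}(b), there are $K$ and $l_0\ge1$ such that a particle at a calm point dies from competition at rate at most $K$, and the competitors farther than $l_0$ contribute at most $\kappa$ to this rate. We enlarge $l_0$ so that $b(B(0,l_0))\ge1-\kappa$.

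\begin{lemma}\label{Lphi}
There are $p\ge2$, $l_1>2l_0$ and $\epsilon\in(0,1/2]$ such that the function $\phi(x)=(1-|x|^2/l_1^2)_+^p$ satisfies, for $|x|\le l_1$,
\begin{equation}\label{phi}
(1-\kappa)\,b*\phi-2\epsilon|\nabla\phi|\ge\big(1-4\kappa+K\mathbf 1_{\{|x|>l_1-2l_0\}}\big)\phi .
\end{equation}
\end{lemma}

\begin{proof}
By rotation invariance, there is $h>0$ such that $b(\{|\xi|\le l_0,\ \xi\cdot u\le-2h\})\ge h$ for all $u$. Choose $p\ge2$ with $h(1+h/(4l_0))^p\ge2(K+1)$, and then take $l_1$ large.

Let $l_1-2l_0<|x|\le l_1$ and $u=x/|x|$. For the displacements just mentioned, $|x+\xi|^2\le|x|^2-hl_1$, whereas $l_1^2-|x|^2\le4l_0l_1$. Hence $b*\phi(x)\ge2(K+1)\phi(x)$ and $b*\phi(x)\ge h(h/l_1)^p$.

Let $|x|\le l_1-2l_0$. Then $l_1^2-|x|^2\ge2l_0l_1$, and Jensen's inequality for the restriction of $b$ to $B(0,l_0)$ gives
\[
b*\phi(x)\ge(1-\kappa)\big(1-l_0/(2l_1)\big)^p\phi(x)\ge(1-\kappa)^2\phi(x).
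\]
In particular, $b*\phi$ is bounded away from zero on $B(0,l_1)$. Choose $\epsilon$ so that $2\epsilon|\nabla\phi|\le\kappa\,b*\phi$ there. The left-hand side of \eqref{phi} is then at least $(1-2\kappa)b*\phi$, which suffices.
\end{proof}

Put $l_2=l_1+2+\sqrt d$. Given $n_0\ge1$, we call $x\in\R^d$ a \emph{nest} of $\gamma$ if
\[
\langle\gamma,\phi(\cdot-x)\rangle\ge n_0\quad\text{and}\quad\langle\gamma,\theta_z\rangle\le C_0N\ \text{ for all }z\in\Z^d\text{ with }|z-x|<l_2 .
\]
The nests of $\gamma$ form a compact set, so one of them can always be selected measurably.

\begin{lemma}\label{Lnest}
For each $\varepsilon_0>0$, there is $n_0$ such that the following holds for all large $N$. If $S$ is a set of nests of $\gamma$ with mutual distances at least $\epsilon$, then for each $u$,
\[
\PP_\gamma\big(\text{for each }x\in S,\ x+\epsilon u\text{ or }x+2\epsilon u\text{ is not a nest of }\gamma_1\big)\le\varepsilon_0^{|S|}.
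\]
\end{lemma}

\begin{proof}
Choose $S'\subset S$ with mutual distances larger than $2l_2+2$ and $|S'|\ge c|S|$. A failure at $x\in S'$ has a cause of one of the following types:
\begin{itemize}
\item[(1)] $Y^z_1>C_0N$ for some $z$ with $|z-x|<l_2+1$;
\item[(2)] $\sup_{t\le1}Y^z_t>3C_0N$ for some $z$ with $|z-x|<l_2$;
\item[(3)] (2) does not occur, and $X_1<n_0$, where $X_t=\langle\gamma_t,\phi(\cdot-x-ti\epsilon u)\rangle$ and $i\in\{1,2\}$.
\end{itemize}
There are at most $C^{|S'|}$ ways to assign the causes, including $z$ or $i$, and at least a third of them have the same type. By Lemma \ref{Lexp}, $n$ prescribed causes of type (1), or of type (2), occur together with probability at most $e^{-Nn}$. It remains to obtain the bound $(Ce^{-cn_0})^n$ for type (3).

Put $\chi=\kappa/(1+K)$, $\chi_t=\chi e^{-\kappa t}$ and $F=\exp(-\chi_tX_t)$. Let $\zeta_x$ be the time at which (2) first occurs. Before $\zeta_x\wedge1$, all the particles $y$ contributing to $X_t$ are at calm points. Write $\tilde y=y-x-ti\epsilon u$. We use $1-e^{-s}\ge s(1-s)$ and $e^s-1\le s(1+s)$ on $[0,1]$, and discard the births from the other particles, which can only decrease $F$. By \eqref{phi} and $1=m+10\kappa$, this yields
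\[
(\partial_t+L)F\le\chi_tF\sum_{y\in\gamma_t}\phi(\tilde y)\Big(\frac1NE^a(y,\gamma_t\setminus y)-4\kappa-K\mathbf 1_{\{|\tilde y|>l_1-2l_0\}}\Big).
\]
The terms with $|\tilde y|>l_1-2l_0$ are nonpositive. Since $\phi\ge c$ on $B(0,l_1-l_0)$, the other terms have $E^a/N\le\kappa+CX_t/N$. So the right-hand side is nonpositive if $X_t\le cN$. Otherwise it is at most $K\chi_tX_te^{-\chi_tX_t}\le e^{-n_0}$, for large $N$. In both cases, $f^x_t=F+e^{-n_0}$ satisfies $(\partial_t+L)f^x\le f^x$ before $\zeta_x\wedge1$.

Distinct points of $S'$ involve disjoint regions, so a jump of the process changes at most one $f^x$. Therefore, for $n$ such points, $e^{-nt}\prod_xf^x_{t\wedge\zeta_x}$ is a supermartingale on $[0,1]$. We have $f^x_0\le2e^{-\chi n_0}$, while (3) implies $\zeta_x>1$ and $f^x_1\ge e^{-\chi_1n_0}$. The required probability is thus at most $(2e\cdot e^{-(\chi-\chi_1)n_0})^n$.
\end{proof}

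\subsection{Steering}

Let $x$ be a nest of $\gamma_0$, and fix a direction $u$. Call $(i,j)\in\Z_+^2$ \emph{occupied} if $x+(i+2j)\epsilon u$ is a nest of $\gamma_{i+j}$. Call it \emph{closed} if it is occupied but one of $(i+1,j)$, $(i,j+1)$ is not. By Lemma \ref{Lnest} and the Markov property, any $n$ given sites are all closed with probability at most $\varepsilon_0^n$.

Consider the cluster of sites reached from $(0,0)$ by up-right paths of occupied sites. Its \emph{lifetime} $\zeta$ is the least $n$ such that the cluster has no site with $i+j=n$. This is a stopping time. Suppose that $\zeta<\infty$, and represent the sites by unit squares. The outer boundary of the cluster is then a circuit through the lower left corner of the initial square, of some length $n\ge2\zeta$. Half of its edges are top or right sides of squares of the cluster, and these squares are closed. So the circuit determines at least $n/4$ closed sites. There are at most $3^n$ such circuits of length $n$. Hence
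\begin{equation}\label{life}
\E_\gamma[4^\zeta;\ \zeta<\infty]\le\sum_{n\ge4}6^n\varepsilon_0^{n/4}\le\frac12 .
\end{equation}
We fix $\varepsilon_0$ so that the last inequality holds, and thereby fix $n_0$. If $\zeta=\infty$, the nest is called \emph{$u$-immortal}. In this case, for each integer $i\ge0$, there is a nest on the segment $x+[\epsilon i,2\epsilon i]u$ after $i$ units of time. The same terms apply to nests at later times.

For an integer $s$, let $\Omega_\rho(x,s)$ be the event that there is a nest in $B(x,6\rho)$ at every integer time in $[s,s+\rho]$.

\begin{lemma}\label{Lsteer}
There is an integer $C_2\ge1$ such that, for all $\gamma,x,y,\rho,\rho'$ and all integers $s\ge3C_2(|x-y|+\rho)$,
\begin{equation}\label{steer}
\PP_\gamma\big(\Omega_\rho(x,0)\setminus\Omega_{\rho'}(y,s)\big)\le(2s+\rho')4^{-\rho}+C2^{-\rho'}\mathbf 1_{\{\rho'<\rho\}}.
\end{equation}
\end{lemma}

\begin{proof}
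Call a nest \emph{homing} if it is $u$-immortal for the direction $u$ pointing from it to $y$. For a nest at $y$, use any fixed direction. Fix a ball and a time window of length $\rho$ with integer ends. We claim that the event that this ball contains a nest at each integer time of the window, but none of these nests is homing, has probability at most $4^{-\rho}$. Indeed, select a nest at the start of the window, and a new one each time the lifetime of the previous one expires. On the event in question, for some $j$, the first $j$ lifetimes are finite and their sum exceeds $\rho$. By \eqref{life} and the strong Markov property, the probability of this is at most $4^{-\rho}\sum_{j\ge1}2^{-j}$.

Put $I_j=[2j\rho,(2j+1)\rho]$, $\varrho_0=|x-y|+6\rho$ and $\varrho_{j+1}=\max\{\varrho_j-\epsilon\rho,3\rho\}$. A homing nest in $B(y,\varrho_j)$ yields, $i$ units of time later, a nest within distance $\max\{\varrho_j-\epsilon i,i\}$ of $y$. If it occurs during $I_j$, it thus yields nests in $B(y,\varrho_j)$ at all integer times between $I_j$ and $I_{j+1}$, and nests in $B(y,\varrho_{j+1})$ at all integer times of $I_{j+1}$. The radius $\varrho_j$ reaches $3\rho$ by time $2\varrho_0/\epsilon+2\rho\le C_2(|x-y|+\rho)$. Applying the claim to each window, we get
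\begin{equation}\label{steer0}
\PP_\gamma\big(\Omega_\rho(x,0)\setminus\Omega_{\rho'}(y,s)\big)\le(s+\rho')4^{-\rho},\qquad \rho'\ge\rho/2,\quad s\ge C_2(|x-y|+\rho).
\end{equation}
This proves \eqref{steer} for $\rho'\ge\rho$. For $\rho'<\rho$, use \eqref{steer0} first to pass to $\Omega_\rho(y,s-2C_2(\rho-\rho'))$. Then use it to halve $\rho$ repeatedly, in steps of durations $C_2\rho,C_2\rho/2,\dots,2C_2\rho'$. The errors of these steps sum to at most $C2^{-\rho'}$.
\end{proof}

\subsection{Proof of Lemma \ref{Lcol}}

Take $\rho_*\ge l_1$ large, put $l=6\rho_*+l_1$, and define
\begin{align*}
\G(x,\rho)&=\{\gamma:\ \PP_\gamma(\Omega_\rho(x,0))\ge1-2^{-\rho}\},\\
\Q(w)&=\{\gamma:\ \langle\gamma,\theta_z\rangle\le C_0N\text{ for all }z\in\Z^d\cap B(w,l+l_2)\}.
\end{align*}

(a) A state in $\G(x,\rho)$ has a nest in $B(x,6\rho)$, and hence a particle in $B(x,7\rho)$. Let $s=\lceil3C_2(|x-y|+\rho)\rceil$ and $s'=s+3C_2\rho'$. By the Markov property at time $s'$ and \eqref{steer}, for any $\gamma$,
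\[
\PP_\gamma\big(\Omega_{\rho'}(y,s),\ \gamma_{s'}\notin\G(y,\rho')\big)\le2^{\rho'}\PP_\gamma\big(\Omega_{\rho'}(y,s)\setminus\Omega_{\rho'}(y,s')\big)\le C\rho'2^{-\rho'}.
\]
A second application of \eqref{steer} gives
\begin{equation}\label{hit}
\PP_\gamma\big(\Omega_\rho(x,0),\ \tau(y,\rho')>s'\big)\le Cs'2^{-\min\{\rho,\rho'\}}.
\end{equation}
This implies (a) if $C_1$ is large.

(b) By \eqref{steer} with $\rho'=\rho_*$, the state $\gamma_{\lfloor t\rfloor}$ has a nest in $B(x,6\rho_*)$ with probability at least $1/2$, provided $\rho_*$ is large. Select a particle within distance $l_1$ of this nest. Its death rate is at most $1+K$ while its location stays calm. By Lemma \ref{Lexp}(b), it is alive at time $t$ with conditional probability at least $e^{-1-K}-e^{-N}$. By Lemma \ref{Lexp}(a), $\PP_\gamma(\gamma_t\notin\Q(w))\le Ce^{-N}$. This proves (b) for large $N$.

(c) Start from $\gamma\cup\{w'\}$. By Lemma \ref{Lexp}, outside an event of probability $Ce^{-N}$, the ball $B(w',l_1)$ stays calm during $[0,1]$ and $Y_1^z\le C_0N$ whenever $|z-w'|<l_2$. Attach to each particle an independent Poisson clock of rate $1+K$, in such a way that at a calm point it can die only when its clock rings. Consider the event that, during $[0,1]$, the particle $w'$ is due to have at least $(4/3)^pn_0$ children within distance $l_0$, and neither its clock nor theirs rings. Its probability is positive and independent of $N$. Thus, for large $N$, the point $w'$ is a nest of $\gamma_1$ with probability at least $c$.

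By \eqref{life}, this nest is $u$-immortal, for a fixed $u$, with conditional probability at least $1/2$. Then $\Omega_\rho(w',1)$ occurs for every $\rho$. Since $|w-w'|\le7\rho_*$, we can sum \eqref{hit} over $\rho\ge\rho_*$, with a total of at most $1/4$ for large $\rho_*$. For large $C_1$ and small $c_1$, this gives the stronger statement
\begin{equation}\label{allrho}
\PP_{\gamma\cup\{w'\}}\big(\tau(w,\rho)\le C_1\rho\text{ for all }\rho\ge\rho_*\big)\ge c_1.
\end{equation}

(d) As long as two particles are within distance $r_*$, the next event may be the death of one of them. So, with positive probability, the process reaches a nonempty subset of $\gamma$ with mutual distances larger than $r_*$. In such a state, $\langle\cdot,\theta_z\rangle\le C\le C_0N$ for all $z$ if $N$ is large. Now apply \eqref{allrho} with $w=w'$ one of its particles. \qed

\section{The Lower Bound}\label{S6}

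\subsection{The statement}

In this section, the model is viable and the tail of $b$ is arbitrary. Let $M\ge2^8$ be a power of four, to be fixed below. Put
\[
r_k=M^k,\qquad \rho_k=r_k^{1/2},\qquad D_k=r_k^{9/8},\qquad T_k=r_k^{7/6},\qquad \tau_k(y)=\tau(y,\rho_k)\wedge T_k,
\]
and $\hat\alpha_k=r_k^{d+1}(\bar b(r_k)-\bar b(r_{k+1}))$. For $\mu>0$, which plays the role of an inverse speed, we say that $H_k(\mu)$ holds if
\begin{equation}\label{Hk}
\E_\gamma\exp\frac{\tau_k(y)-\mu|x-y|}{2\mu r_k}\le e\qquad\text{whenever }\gamma\in\G(x,\rho_k),\ |x-y|\le D_k .
\end{equation}

\begin{lemma}\label{Llow}
There are $M$, $k_0$ and $c_3\in(0,1/20]$ such that $H_k(\mu_k)$ holds for all $k\ge k_0$, where $\mu_{k_0}=C_1$ and, for $k>k_0$,
\begin{equation}\label{mu}
\begin{gathered}
\tilde\mu_k=\mu_{k-1}\big(1+2r_{k-1}^{-1/8}\big),\qquad \mu_k=\tilde\mu_k(1-c_3\hat\delta_k),\\
\hat\delta_k=\min\{1/(4M),\ (\tilde\mu_k\hat\alpha_k)^q\}.
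\end{gathered}
\end{equation}
\end{lemma}

\subsection{The proof}

We choose $k_0$ after $M$, as large as needed. Then \eqref{mu} implies that $\mu_k$ and $\tilde\mu_k$ lie in $[r_k^{-1/8},2C_1]$. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in the states and points involved.

We bound $\tau_k(y)$ by the time needed to visit several sets $\G(\cdot,\cdot)$ in succession. Such a route will have at most $r_k$ legs, of length at most $D_k$ each, and will use only $\rho_{k-1}$ and $\rho_k$. Call a route \emph{exceptional} if one of its legs takes longer than the time $t$ in Lemma \ref{Lcol}(a). On other routes, a leg of length at most $D_i$ between two sets $\G(\cdot,\rho_i)$ is not affected by the truncation at $T_i$. Each exponential moment below has a denominator of at least $r_{k-1}^{7/8}$. Exceptional routes therefore contribute to it at most
\begin{equation}\label{exc}
r_kT_k^2\,2^{-\rho_{k-1}}\exp\big(T_kr_{k-1}^{-7/8}\big)=o(1),
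\end{equation}
because $7/6-7/8<1/2$. On the remaining routes, we multiply the estimates for the legs by the strong Markov property.

A route with a single leg bounds the left-hand side of \eqref{Hk}, for $\mu=C_1$, by $e^{\rho_k/r_k}+o(1)$. This proves $H_{k_0}(C_1)$. Assume now $H_{k-1}(\mu_{k-1})$, and abbreviate
\[
r=r_k,\qquad\mu=\tilde\mu_k,\qquad s=\mu r,\qquad X=(\tau_k(y)-\mu|x-y|)/s.
\]
Note that $\rho_k=o(s)$. In what follows, $\gamma\in\G(x,\rho_k)$ and $|x-y|\le D_k$.

\subsubsection{Concentration}
Go first to $\G(x,\rho_{k-1})$. Then go along the segment from $x$ to $y$ in $n=\lfloor|x-y|/D_{k-1}\rfloor+1$ equal legs, and finally go to $\G(y,\rho_k)$. With $s'=2\mu_{k-1}r_{k-1}$, we get
\[
\E_\gamma\exp\frac{\tau_k(y)-\mu_{k-1}|x-y|}{s'}\le e^{n+4C_1\rho_k/s'}+o(1).
\]
By \eqref{mu}, $n\le1+(\mu-\mu_{k-1})|x-y|/s'$ and $s'\le2s/M$. Jensen's inequality then gives
\begin{equation}\label{conc}
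\E_\gamma e^{MX/2}\le3 .
\end{equation}
Take $M$ so large that $3e^{-M/160}\le1/2$. Since $\mu D_k+s<T_k$, it follows that
\begin{equation}\label{ontime}
\PP_\gamma\big(\tau(y,\rho_k)\le\mu|x-y|+s/80\big)\ge1/2.
\end{equation}

\subsubsection{One shortcut}
Put $\Delta=r/\hat\delta_k\in[4Mr,\infty]$, and suppose in this step that $|x-y|=\Delta\le D_k$. We show that
\begin{equation}\label{gain}
\PP_\gamma(X\le-1/10)\ge c_2,
\end{equation}
where $c_2\in(0,1]$, like all the constants $c$ in this step, depends neither on $k$ nor on $M$.

Consider the cylinder of radius $\sqrt{r\Delta}/10$ whose axis is the part of the segment $[x,y]$ at distances between $\Delta/4$ and $\Delta/2$ from $x$. Let $\mathcal T$ be the set of points of the grid $3l\Z^d$ in this cylinder. Then
\begin{equation}\label{tube}
|\mathcal T|\ge c\Delta(r\Delta)^{(d-1)/2},\qquad |z-x|+|y-z|\le\Delta+0.03\,r,\quad z\in\mathcal T.
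\end{equation}
For $z\in\mathcal T$, let $u_z$ be the direction from $z$ to $y$, and put
\[
\Xi_z=\{\xi:\ r\le|\xi|<Mr,\ \xi\cdot u_z\ge|\xi|/2\},\qquad I_z=\mu|z-x|+[s/40,s/20].
\]
For $\xi\in\Xi_z$, we have $|y-z|\ge2|\xi|$, and hence
\begin{equation}\label{closer}
|y-z-\xi|\le|y-z|-\frac{|\xi|}2+\frac{|\xi|^2}{2|y-z|}\le|y-z|-\frac r4 .
\end{equation}

Call a birth at time $t$ \emph{useful} if, for some $z\in\mathcal T$, we have $t\in I_z$, the parent is the lexicographically first particle in $B(z,l)$, the displacement $\xi$ lies in $\Xi_z$, and $\gamma_{t-}\in\Q(z+\xi)$. The balls $B(z,l)$ are disjoint. The compensator $\Lambda_t$ of the number of useful births thus has total mass
\[
\Lambda_\infty=\sum_{z\in\mathcal T}\int_{I_z}dt\int_{\Xi_z}b(d\xi)\,\mathbf 1\{\gamma_t\cap B(z,l)\ne\varnothing,\ \gamma_t\in\Q(z+\xi)\}.
\]
Let $\bar\Lambda$ be the same expression without the indicator. By \eqref{iso}, \eqref{tube} and \eqref{mu},
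\[
\bar\Lambda\ge c\,\Delta(r\Delta)^{(d-1)/2}\,\mu r\,\hat\alpha_kr^{-d-1}=c\,\mu\hat\alpha_k\hat\delta_k^{-1/q}\ge c.
\]
By \eqref{ontime} with target $z$, followed by Lemma \ref{Lcol}(b), the indicator has expectation at least $c_1/2$. Since $\Lambda_\infty\le\bar\Lambda$, it follows that $\PP_\gamma(\Lambda_\infty\ge c')\ge c_1/4$ for a constant $c'>0$ independent of $k$ and $M$. If $\zeta$ is the time of the first useful birth, then
\[
\PP_\gamma(\zeta<\infty)=\E_\gamma\Lambda_\zeta\ge c'\big(\PP_\gamma(\Lambda_\infty\ge c')-\PP_\gamma(\zeta<\infty)\big).
\]
Hence $\PP_\gamma(\zeta<\infty)\ge c$.

After the first useful birth, apply Lemma \ref{Lcol}(c) with $w=z+\xi$, and then apply \eqref{ontime} from $w$ to $y$. With conditional probability at least $c_1/2$, we get
\[
\tau(y,\rho_k)\le\mu|z-x|+\frac s{20}+C_1\rho_k+\mu|y-w|+\frac s{80}\le\mu\Delta-\frac s{10},
\]
where the last inequality follows from \eqref{tube} and \eqref{closer}. This proves \eqref{gain}.

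By \eqref{conc}, $\E_\gamma e^{\max\{X,0\}}\le4^{2/M}$. Set $c_3=c_2/20$, and fix $M$ so large that the second inequality in
\begin{equation}\label{neg}
\E_\gamma e^X\le4^{2/M}-c_2(1-e^{-1/10})\le e^{-c_3}
\end{equation}
holds. The first one follows from \eqref{gain}.

\subsubsection{Successive shortcuts}
For an arbitrary $|x-y|\le D_k$, go along the segment in $n=\lfloor|x-y|/\Delta\rfloor$ legs of length $\Delta$, followed by one shorter leg. If $\Delta>D_k$, then $n=0$. By \eqref{neg} and \eqref{conc},
\[
\E_\gamma[e^X;\ \text{the route is not exceptional}]\le e^{-c_3n}3^{2/M}.
\]
By \eqref{mu}, $(\tau_k(y)-\mu_k|x-y|)/s\le X+c_3(n+1)$. Together with \eqref{exc}, this yields
\[
\E_\gamma\exp\frac{\tau_k(y)-\mu_k|x-y|}{s}\le e^{c_3}3^{2/M}+o(1)\le e.
\]
Since $2\mu_kr_k\ge s$, Jensen's inequality gives $H_k(\mu_k)$. \qed

\subsection{Completing the proof of Theorems \ref{T1} and \ref{T2}}

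It remains to prove claims (ii). By \eqref{mu} and $\tilde\mu_k\le2C_1$,
\[
\mu_k^{-q}\ge\tilde\mu_k^{-q}(1+qc_3\hat\delta_k)\ge\big(1+2r_{k-1}^{-1/8}\big)^{-q}\mu_{k-1}^{-q}+c\min\{1,\hat\alpha_k^q\}.
\]
The product of the factors $1+2r_k^{-1/8}$ converges, so that
\begin{equation}\label{mulow}
\mu_k^{-q}\ge c\Big(1+\sum_{j\le k}\min\{1,\hat\alpha_j^q\}\Big).
\end{equation}
Put $\bar\alpha_j=r_j^{d+1}\bar b(r_j)=\sum_{i\ge0}M^{-i(d+1)}\hat\alpha_{j+i}$. Since $q\le1$,
\[
V(r_k)^q\le1+M^2\sum_{j<k}\bar\alpha_j^q,\qquad \bar\alpha_j^q\le\sum_{i\ge0}M^{-2i}\hat\alpha_{j+i}^q.
\]
If $J(b)=\infty$, it follows that $\sum_j\hat\alpha_j^q=\infty$, and then $\mu_k\to0$ by \eqref{mulow}. If $\bar b(r)=O(r^{-d-1})$, the numbers $\hat\alpha_j$ are bounded, and the same inequalities give $1/\mu_k\ge cV(r_k)$.

Let $w$ be as in Lemma \ref{Lcol}(d). For a large integer $t$, define $k$ by $r_k\le t^{19/20}<r_{k+1}$. Then $r_k\ge\sqrt t$, $D_k\ge t^{21/20}$ and $T_k>t$. Put $\ell_t=\min\{t/(2\mu_k),D_k\}$, and let $y=w+\ell_tu$, where $u$ is one of the $2d$ coordinate directions. By $H_k(\mu_k)$, for each $\gamma\in\G(w,\rho_k)$,
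\[
\PP_\gamma\big(\tau(y,\rho_k)>3t/4\big)\le\exp\Big(1-\frac{t}{8\mu_kr_k}\Big)\le\exp(1-ct^{1/20}).
\]
We apply this at time $\tau(w,\rho_k)$ and use the Borel-Cantelli lemma. Almost surely on the event in Lemma \ref{Lcol}(d), for all large $t$, each of the $2d$ sets $\G(y,\rho_k)$ is visited by time $t$. By Lemma \ref{Lcol}(a), each ball $B(y,C_1\rho_k)$ has then contained a particle. Hence
\[
\underline R_t\ge\ell_t/\sqrt d-|w|-C_1\sqrt t .
\]
If $J(b)=\infty$, then $\ell_t/t\to\infty$. If $\bar b(r)=O(r^{-d-1})$, then $V(t)=O((\log t)^{1/q})$, and so $\ell_t\ge ctV(\sqrt t)$. As $\underline R_t$ is nondecreasing, both conclusions extend to real $t$. \qed

\appendix

\section{The proof of Proposition \ref{Pkey}}

(a) Partition $\R^d$ into congruent cubes $U$ of diameter $r_*$ and volume $\upsilon$. Put $n_U=|\eta\cap U|$ and $f_U=\inf_Uf$. For $x\in\eta\cap U$, Assumption \ref{A1}(iii) gives $a_*+E^a(x,\eta\setminus x)\ge a_*n_U$. By the Cauchy-Schwarz inequality, the left-hand side of \eqref{key} is therefore at least
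\[
a_*\sum_Uf_Un_U^2\ge a_*\frac{\big(\sum_Uf_Un_U\big)^2}{\sum_Uf_U}.
\]
By \eqref{slow}, $\sum_Uf_Un_U\ge e^{-1}\langle\eta,f\rangle$, and clearly $\upsilon\sum_Uf_U\le\langle f\rangle$. This proves \eqref{key} with $\omega=a_*\upsilon e^{-2}$.

(b) Since $\sum_za_z<\infty$, there are positive summable numbers $w_z$ such that $a_z/w_z\to0$ as $|z|\to\infty$. The function $\psi(x)=\sum_zw_ze^{-|x-z|}$ is integrable and satisfies \eqref{slow}. The ratio $a/\psi$ is bounded and vanishes at infinity. Set
\[
\theta=c\sum_{n\ge0}2^{-n}\,b^{*n}*\psi\ \ge\ c\,\psi.
\]
Convolution with $b$ preserves \eqref{slow} and the integral. So $\theta$ has the properties just listed for $\psi$, and in addition $b*\theta=2(\theta-c\psi)\le2\theta$. Finally, \eqref{slow} gives $\sum_z\theta_z\le e^{\sqrt d}\langle\theta\rangle$, which is at most $1/4$ for small $c$. \qed

\end{document}
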